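# Walls From Composition Factors in Totally Disconnected Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach to every totally disconnected, locally compact group a canonical action on a CAT(0) cube complex, built from the non-abelian composition factors of its compact open subgroups. The action has unbounded orbits unless the group is locally prosoluble modulo a compact normal subgroup. We apply this in four directions. First, every totally disconnected, locally compact group with Kazhdan's Property (T) is locally prosoluble modulo a compact normal subgroup. Second, a compactly generated, topologically simple group that is not locally prosoluble has non-trivial scale function and is not locally hereditarily just infinite; if it has the Howe–Moore property, it is a locally primitive group acting on a tree. Third, we prove a Thompson–Wielandt-type alternative for locally semiprimitive groups and answer a question of Tornier on primitive local actions. Finally, we bound the insoluble part of vertex stabilizers in vertex-transitive expanders.

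## Introduction

By van Dantzig's theorem, a totally disconnected, locally compact (t.d.l.c.) group has arbitrarily small compact open subgroups. A central problem of the subject is to decide which global properties these subgroups dictate. For a group acting on a locally finite graph, one asks what the actions of a vertex stabilizer on balls reveal about the group and the graph.

On trees, insoluble local actions have strong consequences. Burger–Mozes [BM00, Proposition 3.3.1] treat closed, non-discrete, vertex-transitive groups whose local action $F$ is $2$-transitive with simple non-abelian point stabilizers, and show that the universal group $\mathrm U(F)$ is the only one. Tornier [Tor23] recasts this in terms of actions on balls and asks what happens when $F$ is merely primitive. Radu [Rad17] classifies the boundary-$2$-transitive groups with alternating or symmetric local actions of degree at least $6$. Reid [Rei23] shows that, with one exceptional pair of local actions, insoluble point stabilizers force a boundary-$2$-transitive group to have non-trivial half-tree fixators.

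In all of these results the tree is given. We show that insolubility produces half-spaces by itself, in every t.d.l.c. group. They come from the following subgroups, which Wielandt [Wie39] introduced for finite groups.

**Definition 2.1.** An *atom* is a profinite group $A$ with an open normal subgroup $A^\flat$ such that $A/A^\flat$ is non-abelian simple and $A^\flat$ contains every proper closed normal subgroup of $A$. For a profinite group $U$, let $\mathcal A(U)$ be the set of closed subnormal subgroups of $U$ that are atoms.

For any two compact open subgroups $U,V$ of a t.d.l.c. group $G$, the sets $\mathcal A(U)$ and $\mathcal A(V)$ turn out to differ in finitely many elements. Hence $G$ acts on a CAT(0) cube complex, in general of infinite dimension, with displacement function
$$\ell_U(g):=|\mathcal A(U)\,\triangle\,\mathcal A(gUg^{-1})|.$$
Call $G$ *locally prosoluble* if it has an open prosoluble subgroup. Our main result is the following.

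**Theorem 3.3.** Let $G$ be a t.d.l.c. group and $U\le G$ compact open. Then $\ell_U$ is bounded if and only if $G$ has a compact normal subgroup $K$ such that $G/K$ is locally prosoluble.

No assumption is made on generation, transitivity or local actions. Section 4 contains four applications. The first shows that a global rigidity property restricts the local structure.

**Theorem 4.1.** Let $G$ be a t.d.l.c. group with Property (T), or merely Property FW. Then $G$ has a compact normal subgroup $K$ such that $G/K$ is locally prosoluble.

For instance, $\mathrm{Aut}(T_d)$ with $d\ge6$ embeds continuously into no t.d.l.c. Kazhdan group, whereas every countable group embeds into a discrete one. The theorem also constrains the Cayley graphs and the commensurated subgroups of all discrete Kazhdan groups, see Corollary 4.3.

Next, let $\mathscr S$ be the class of non-discrete, compactly generated, topologically simple t.d.l.c. groups. A well-known problem asks whether every group in $\mathscr S$ has an element of non-trivial scale, or at least one with non-trivial contraction group, see [CRW14] and [CM18]. Caprace–Reid–Willis [CRW17] give a positive answer for groups with two commuting, non-trivial locally normal subgroups. We give one for all groups that are not locally prosoluble.

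**Theorem 4.6.** Let $G\in\mathscr S$ not be locally prosoluble.

1. The group $G$ is not uniscalar, and some element of $G$ has unbounded contraction group.
2. No non-trivial locally normal subgroup of $G$ is virtually contained in all others. In particular, $G$ has no hereditarily just infinite open subgroup.
3. If every proper open subgroup of $G$ is compact, then $G$ is a closed, locally primitive automorphism group of a locally finite tree, and some half-tree has non-trivial pointwise stabilizer.

Part 2 shows that the hereditarily just infinite groups which Wilson [Wil10] builds from non-abelian simple groups are never open in a group in $\mathscr S$. Part 3 applies to groups with the Howe–Moore property. For these, the setting of Burger–Mozes is thus forced unless the group is locally prosoluble.

For the locally semiprimitive groups studied in [Tor23], the alternative is already decided by the fixator $H_{xy}^{[1]}$ of the neighbours of an edge. When vertex stabilizers are finite, this is a $p$-group by the Thompson–Wielandt theorem, see [Spi12].

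**Theorem 4.7.** Let $H\le\mathrm{Aut}(\Gamma)$ be closed, vertex-transitive and locally semiprimitive, and let $x,y$ be adjacent. Then $H^{[1]}_{xy}$ is prosoluble, or there is $g\in H$ for which $\ell_{H_x}(g^n)$ grows linearly in $n$.

Atoms also answer the question in [Tor23, Section 3.4.3]: the rigidity theorem proved there holds for all primitive local actions with simple non-abelian point stabilizers (Theorem 4.9). Finally, Theorem 4.10 is a finite counterpart of Theorem 4.1 for expander graphs.

The closest earlier results known to us are the following. Caprace–Marquis–Reid [CMR24] obtain actions on trees from local data, assuming that a special kind of compact subgroup exists. Genevois–Lonjou–Urech [GLU24] construct actions on cube complexes for Neretin's groups. Composition factors are compared across commensurate subgroups in work on commensurators of free groups [BEL+25]. Section 2 is a profinite version of Wielandt's theory; the new point is that his subgroups form a commensurated set. Our method does not see abelian composition factors, and the scale problem for locally prosoluble groups in $\mathscr S$ is not settled here.

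## 1. Preliminaries

This section fixes notation and records two standard lemmas.

### 1.1. Groups and Graphs

Subnormal series in topological groups are finite and consist of closed subgroups. For a finite group $Q$, let $\nu(Q)$ be the number of its non-abelian composition factors, counted with multiplicity. An infinite profinite group is *hereditarily just infinite* if every non-trivial closed normal subgroup of every open subgroup is open.

Let $G$ be a t.d.l.c. group. A *locally normal subgroup* is a compact subgroup with open normalizer. Such a subgroup is normal in some compact open subgroup. The group $G$ is *uniscalar* if every element normalizes a compact open subgroup; equivalently, the scale function of [Wil94] is identically $1$. The *contraction group* of $g\in G$ is $\{u\in G\mid g^nug^{-n}\to1\}$. If $G$ is metrizable and $g$ normalizes no compact open subgroup, then the contraction group of $g$ or of $g^{-1}$ is *unbounded*, meaning not relatively compact [BW04, Proposition 3.24].

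Graphs are simple, connected and locally finite. An *arc* is an ordered pair of adjacent vertices. Let $\Gamma$ be a graph with vertex set $V\Gamma$ and let $H\le\mathrm{Aut}(\Gamma)$. Write $H_x^{[1]}$ for the pointwise stabilizer of the ball $B(x,1)$. For adjacent $x,y$, put $H_{xy}:=H_x\cap H_y$ and $H_{xy}^{[1]}:=H_x^{[1]}\cap H_y^{[1]}$. Then
$$H_{xy}^{[1]}\unlhd H_x^{[1]}\unlhd H_{xy},\tag{1}$$
and $H_x^{[1]}/H_{xy}^{[1]}$ is the group that $H_x^{[1]}$ induces on the neighbours of $y$.

The *local action* of $H$ at $x$ is the group induced by $H_x$ on the neighbours of $x$. We call $H$ *locally primitive* or *locally semiprimitive* if all its local actions are primitive or semiprimitive, respectively. Here a transitive group is *semiprimitive* if each of its normal subgroups is transitive or semiregular.

A compactly generated t.d.l.c. group $G$ acts vertex-transitively on a graph with compact open stabilizers, a *Cayley–Abels graph*. If this graph has more than one end, then $G$ splits non-trivially as an amalgamated product or HNN extension over a compact open subgroup. See [Abe74] and [KM08].

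### 1.2. Commensurated Subsets

Let a topological group $G$ act on a set $Z$ with open point stabilizers. A subset $M\subseteq Z$ is *commensurated* if its setwise stabilizer is open and $\ell_M(g):=|M\triangle gM|$ is finite for all $g\in G$.

The subsets of $Z$ that differ from $M$ in finitely many elements are then the vertices of a CAT(0) cube complex. The combinatorial distance between two vertices is the size of their symmetric difference, and $G$ acts with open vertex stabilizers. The group $G$ has *Property FW* if all functions $\ell_M$ arising in this way are bounded. See [Cor13] for these notions and [BPP95] for the first part of the next lemma.

**Lemma 1.1.** If $\ell_M$ is bounded, then $M$ differs from a $G$-invariant subset of $Z$ in finitely many elements. Moreover, Property (T) implies Property FW.

*Proof.* The group $G$ acts continuously by isometries on the real affine Hilbert space $1_M+\ell^2(Z)$, and $\|1_{gM}-1_M\|^2=\ell_M(g)$. If $\ell_M$ is bounded, the circumcenter $f$ of the orbit of $1_M$ is fixed. The set $\{z\in Z\mid f(z)>1/2\}$ is then as required. If $G$ has Property (T), there is a fixed point by Delorme's theorem [BHV08, Theorem 2.12.4], so $\ell_M$ is bounded. $\square$

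The following is a form of Dietzmann's lemma.

**Lemma 1.2.** Let $U$ be a subgroup of a group $G$, and let $\mathcal B$ be a conjugation-invariant set of subgroups of $G$. Suppose that at most $m$ members of $\mathcal B$ are not contained in $U$. Then every element of $\langle\mathcal B\rangle$ lies in a coset $b_1\cdots b_nU$, where $n\le m$ and each $b_i$ belongs to one of these exceptional members.

*Proof.* Write the coset of a given element as $b_1\cdots b_nU$ with $b_i\in B_i\in\mathcal B$ and $n$ minimal. The identity $bc=(bcb^{-1})b$ lets us move any $b_i$ to the right without changing $b_i$ or the number of factors. If $B_i\le U$, we can thus absorb $b_i$ into $U$. If $B_i=B_j$ with $i<j$, we can merge $b_i$ with $b_j$. By minimality, the $B_i$ are therefore exceptional and pairwise distinct. $\square$

## 2. Atoms of Profinite Groups

In this section, we realize each non-abelian composition factor of a profinite group by a canonical subgroup.

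**Definition 2.1.** An *atom* is a profinite group $A$ with an open normal subgroup $A^\flat$ such that $A/A^\flat$ is non-abelian simple and $A^\flat$ contains every proper closed normal subgroup of $A$. For a profinite group $U$, let $\mathcal A(U)$ be the set of closed subnormal subgroups of $U$ that are atoms.

Note that an atom has no non-trivial finite soluble continuous quotient.

**Lemma 2.2.** Let $U$ be profinite and let $M\unlhd U$ be open with $U/M$ non-abelian simple. Then exactly one $A\in\mathcal A(U)$ is not contained in $M$. It is normal in $U$, and $A^\flat=A\cap M$.

*Proof.* Put $S:=U/M$. A subnormal subgroup of $U$ that is not contained in $M$ maps onto $S$. If two closed normal subgroups map onto $S$, then so does their commutator, because $S$ is perfect, and hence so does their intersection. The compact sets $N\setminus M$, where $N\unlhd U$ is closed and maps onto $S$, therefore have a common point. So there is a least closed normal subgroup $A$ of $U$ that maps onto $S$.

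By the same argument, $A$ has a least closed normal subgroup that maps onto $S$. This subgroup is invariant under conjugation by $U$, hence equals $A$. Thus $A$ is an atom with $A^\flat=A\cap M$.

Now let $C\in\mathcal A(U)$ with $C\not\le M$. Then $C^\flat=C\cap M$. Choose a series $U=C_0\unrhd C_1\unrhd\dots\unrhd C_n=C$, and suppose that $A\le C_i$ for some $i<n$. Then $A\cap C_{i+1}$ is normal in $A$ and contains $[A,C_{i+1}]$, which maps onto $S$. So $A\le C_{i+1}$. By induction, $A\le C$. Since $A$ is normal in $C$ and not contained in $C^\flat$, we get $A=C$. $\square$

**Proposition 2.3.** Let $U$ be profinite and $V\le U$ closed.

1. If $V$ is subnormal, then $\mathcal A(V)=\{A\in\mathcal A(U)\mid A\le V\}$.
2. If $V$ is open and normal, then $|\mathcal A(U)\setminus\mathcal A(V)|=\nu(U/V)$.
3. If $V$ is normal, then $U/V$ is prosoluble if and only if $\mathcal A(U)=\mathcal A(V)$. It is virtually prosoluble if and only if $\mathcal A(U)\setminus\mathcal A(V)$ is finite.
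4. Each $A\in\mathcal A(U)$ is contained in only finitely many members of $\mathcal A(U)$.

*Proof.* Part 1 follows by concatenating subnormal series, and by intersecting them with $V$. For part 2, pull back a composition series of $U/V$. An abelian step loses no atom, and a non-abelian step loses exactly one by Lemma 2.2.

For part 3, note that $V$ is the intersection of the open normal subgroups $W$ containing it. Hence
$$|\mathcal A(U)\setminus\mathcal A(V)|=\sup\nolimits_W\nu(U/W).$$
This gives the first assertion. The supremum is finite if and only if $\mathcal A(W)=\mathcal A(V)$ for some $W$, which gives the second.

For part 4, choose an open normal subgroup $W$ with $A\not\le W$. Every atom of $U$ containing $A$ lies in the finite set $\mathcal A(U)\setminus\mathcal A(W)$. $\square$

**Proposition 2.4.** Let $U$ be profinite and $A\in\mathcal A(U)$. Then $N_U(A)$ is open. If $B\le U$ is closed and subnormal, then $A\le B$ or $B\le N_U(A)$.

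*Proof.* Let $V\unlhd U$ be open with $A\not\le V$. Then $A\cap V\le A^\flat$. So $A^\flat V$ is an open normal subgroup of $AV$ which does not contain $A$ and has quotient $A/A^\flat$. As $A\in\mathcal A(AV)$, Lemma 2.2 shows that $A\unlhd AV$. Thus $V\le N_U(A)$, which proves the first assertion.

Suppose that $A\not\le B$. A subnormal series from $B$ to $U$ has consecutive terms $B''\unlhd B'$ with $A\le B'$ and $A\not\le B''$. Choose an open normal subgroup $V$ of $B'$ that contains $B''$ but not $A$. By the first paragraph, applied to $B'$, the group $V\ge B$ normalizes $A$. $\square$

## 3. Walls

We now let the profinite group range over the compact open subgroups of a t.d.l.c. group $G$.

### 3.1. Definition and Basic Properties

**Definition 3.1.** The set of *walls* of $G$ is $\mathcal W(G):=\bigcup_U\mathcal A(U)$, where $U$ ranges over the compact open subgroups of $G$. The group $G$ acts on it by conjugation.

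By Proposition 2.4, every wall is a locally normal subgroup. So the action has open point stabilizers.

**Proposition 3.2.** Let $U,V\le G$ be compact open. Then $\mathcal A(U)\triangle\mathcal A(V)$ is finite. In particular, $\mathcal A(U)$ is a commensurated subset of $\mathcal W(G)$.

*Proof.* Choose open subgroups $U_1\unlhd U$ and $V_1\unlhd V$ contained in $U\cap V$. Then $W:=U_1\cap V_1$ is normal in $U\cap V$. Hence $W\unlhd U_1\unlhd U$ and $W\unlhd V_1\unlhd V$. By Proposition 2.3, the set $\mathcal A(W)$ is cofinite in both $\mathcal A(U)$ and $\mathcal A(V)$. Finally, $g\mathcal A(U)=\mathcal A(gUg^{-1})$, and $U$ stabilizes $\mathcal A(U)$. $\square$

The resulting cube complex does not depend on $U$. We write $\ell_U$ for $\ell_{\mathc{A}(U)}$. This function is $U$-bi-invariant, and changing $U$ changes it by a bounded amount.

### 3.2. The Dichotomy

**Theorem 3.3.** Let $G$ be a t.d.l.c. group and $U\le G$ compact open. Then $\ell_U$ is bounded if and only if $G$ has a compact normal subgroup $K$ such that $G/K$ is locally prosoluble.

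*Proof.* Suppose that such a $K$ exists. We may replace $U$ by a compact open subgroup containing $K$ for which $U/K$ is prosoluble. Then $\mathcal A(U)=\mathcal A(K)$ by Proposition 2.3. This set is $G$-invariant, so $\ell_U=0$.

Conversely, suppose that $\ell_U$ is bounded. By Lemma 1.1, there is a $G$-invariant set $\mathcal B\subseteq\mathcal W(G)$ with $\mathcal B\triangle\mathcal A(U)$ finite. Say $m$ members of $\mathcal B$ are not contained in $U$, and let $C$ be their union with $\{1\}$. Then $C$ is compact, and $\langle\mathcal B\rangle\subseteq C^mU$ by Lemma 1.2. Hence $K:=\overline{\langle\mathcal B\rangle}$ is a compact normal subgroup of $G$.

The set $\mathcal A(U)\setminus\mathcal A(U\cap K)$ is contained in $\mathcal A(U)\setminus\mathcal B$, so it is finite. By Proposition 2.3, the open subgroup $UK/K\cong U/(U\cap K)$ of $G/K$ is virtually prosoluble. $\square$

We say that $g\in G$ *compresses* a wall $A$ if $gAg^{-1}$ is a proper subnormal subgroup of $A$. Such elements have linear displacement.

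**Lemma 3.4.** Suppose that $g$ compresses $A\in\mathcal A(U)$. Then there is $n_0\le0$ such that $g^nAg^{-n}\in\mathcal A(U)$ if and only if $n\ge n_0$. Moreover, $\ell_U(g^n)\ge n$ for all $n\ge0$, and $g$ normalizes no compact open subgroup.

*Proof.* Put $A_n:=g^nAg^{-n}$ for $n\in\mathbb Z$. These groups decrease strictly, and $A_n\in\mathcal A(U)$ implies $A_{n+1}\in\mathcal A(U)$. By Proposition 2.3(4), only finitely many $A_n$ with $n<0$ belong to $\mathcal A(U)$. This gives $n_0$.

The $n$ walls $A_{n_0},\dots,A_{n_0+n-1}$ lie in $\mathcal A(U)\setminus g^n\mathcal A(U)$, so $\ell_U(g^n)\ge n$. If $g$ normalized a compact open subgroup $V$, we would have $\ell_U(g^n)\le2|\mathcal A(U)\triangle\mathcal A(V)|$ for all $n$. $\square$

### 3.3. Half-Spaces

Let $\Gamma$ be a graph and let $H\le\mathrm{Aut}(\Gamma)$ be closed with finitely many vertex orbits. Put
$$\mathcal A(x):=\mathcal A(H_x^{[1]})\quad\text{and}\quad\mathcal W:=\bigcup\nolimits_{x\in V\Gamma}\mathcal A(x).$$
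The *half-space* of $A\in\mathcal W$ is $\Gamma_A:=\{x\in V\Gamma\mid A\in\mathcal A(x)\}$. For $S\subseteq V\Gamma$, let $\partial S$ be the set of arcs from $S$ to its complement.

**Lemma 3.5.** Retain the above notation.

1. If $x,y$ are adjacent, then $\mathcal A(x)\cap\mathcal A(y)=\mathcal A(H_{xy}^{[1]})$ and $|\mathcal A(x)\setminus\mathcal A(y)|=\nu(H_x^{[1]}/H_{xy}^{[1]})$.
2. Each $A\in\mathcal W$ fixes $\Gamma_A$ pointwise, and $\partial\Gamma_A\neq\emptyset$.
3. The group $H$ has finitely many orbits on $\mathcal W$, and $N_H(A)$ has finitely many orbits on $\partial\Gamma_A$ for each $A\in\mathcal W$.

*Proof.* Part 1 follows from (1) and Proposition 2.3. If $x\in\Gamma_A$, then $A\le H_x$. Since $A$ is non-trivial, $\Gamma_A\neq V\Gamma$, and part 2 follows because $\Gamma$ is connected.

There are finitely many $H$-orbits of arcs. By part 1, there are thus finitely many $H$-orbits of pairs $(A,e)$ with $e\in\partial\Gamma_A$. Together with part 2, this gives part 3. $\square$

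### 3.4. Examples

Every commensurating action of a discrete group is realized by walls, as the following groups of Kepert–Willis type [KW01] show.

**Example 3.6.** Let a discrete group $\Lambda$ commensurate $M\subseteq Z$. Let $L$ be the group of maps $Z\to\mathrm{Alt}(5)$ whose support meets $Z\setminus M$ in a finite set. Declare $U:=\mathrm{Alt}(5)^M$ to be compact open in $G:=L\rtimes\Lambda$. Then $\mathcal A(U)$ consists of the simple factors of $U$, so $\ell_U$ restricts to $\ell_M$ on $\Lambda$.

**Example 3.7.** The group $\mathrm{SL}_3(\mathbb Q_p)$ has Property (T) and is locally pro-$p$. The compact group $\mathrm{Alt}(5)^{\mathbb N}$ has Property (T) and is not locally prosoluble. So abelian composition factors cannot yield walls in general, and the subgroup $K$ in Theorem 3.3 is needed.

## 4. Applications

We treat, in turn, Kazhdan groups, simple groups, locally semiprimitive groups and expanders.

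### 4.1. Kazhdan Groups

**Theorem 4.1.** Let $G$ be a t.d.l.c. group with Property (T), or merely Property FW. Then $G$ has a compact normal subgroup $K$ such that $G/K$ is locally prosoluble.

*Proof.* By Lemma 1.1 and Proposition 3.2, the function $\ell_U$ is bounded. Apply Theorem 3.3. $\square$

**Corollary 4.2.** Let $S\in\mathscr S$ not be locally prosoluble. Then every continuous homomorphism from $S$ to a t.d.l.c. group $G$ with Property FW is trivial.

*Proof.* Let $K$ be as in Theorem 4.1. The induced map $S\to G/K$ is not injective, for otherwise a small compact open subgroup of $S$ would embed into a prosoluble group. Hence $S$ maps into the profinite group $K$. But $S$ has no proper open normal subgroup. $\square$

This applies to the type-preserving subgroup of $\mathrm{Aut}(T_d)$ for $d\ge6$. That group is simple by Tits' theorem, and each of its open subgroups contains a copy of $\mathrm{Alt}(d-1)$.

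Recall that a subgroup is *commensurated* if it is commensurate with all its conjugates.

**Corollary 4.3.** Let $\Lambda$ be a discrete group with Property FW.

1. Let $\Gamma$ be a locally finite Cayley graph of $\Lambda$. Then $\mathrm{Aut}(\Gamma)$ preserves a partition of $V\Gamma$ into finite blocks such that the stabilizer of a block acts on the set of blocks as a virtually prosoluble group.
2. Every commensurated subgroup $\Delta\le\Lambda$ is commensurate with a subgroup $\Delta'$ that induces a finite soluble group on each of its orbits in $\Lambda/\Delta'$.

*Proof.* In part 1, let $G:=\mathrm{Aut}(\Gamma)$. In part 2, let $G$ be the closure of the image of $\Lambda$ in $\mathrm{Sym}(\Lambda/\Delta)$. In both cases a point stabilizer $U$ is compact open, and $G=\Lambda U$. Since $\ell_U$ is $U$-bi-invariant and bounded on $\Lambda$, it is bounded on $G$. Let $K$ be as in Theorem 3.3.

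For part 1, take the $K$-orbits as blocks. For part 2, choose a compact open subgroup $V\ge K$ with $V/K$ prosoluble, and let $\Delta'$ be its preimage in $\Lambda$. Then $\Lambda/\Delta'=G/V$, and $K$ acts trivially on this set. $\square$

**Question 4.4.** Is every group in $\mathscr S$ with Property (T) locally pro-$p$ for some prime $p$?

### 4.2. Simple Groups

Let $G\in\mathscr S$ not be locally prosoluble. Being infinite and topologically simple, $G$ is non-compact and has no non-trivial compact normal subgroup. It therefore acts faithfully on its Cayley–Abels graphs, and is metrizable.

For such a graph, $\mathcal A(x)$ is infinite by Proposition 2.3. By Lemma 3.5(3), some conjugacy class $\mathcal O\subseteq\mathcal W(G)$ meets $\mathcal A(x)$ in an infinite set. By Proposition 3.2, the set $\mathcal O\cap\mathcal A(U)$ is then infinite for every compact open $U$. Fix such a class $\mathcal O$.

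The next proof generates $G$ from finitely many locally normal subgroups, a device also used in [BEW11] and [CRW17].

**Proposition 4.5.** Let $K\le G$ be a non-trivial locally normal subgroup. Then $\mathcal O\cap\mathcal A(K)$ is infinite.

*Proof.* Suppose not, and let $U\le G$ be compact open. The conjugates of $K$ generate a dense subgroup of $G$, so together with $U$ they generate $G$. By compact generation, $G=\langle U,K_1,\dots,K_m\rangle$ for finitely many conjugates $K_i$ of $K$. Choose compact open subgroups $U_i\unrhd K_i$.

By Proposition 3.2 and our assumption, only finitely many members of $\mathcal O\cap\mathcal A(U)$ fail to lie in $\mathcal A(U_i)\setminus\mathcal A(K_i)$ for some $i$. Their $U$-orbits are finite. Removing these orbits from $\mathcal O\cap\mathcal A(U)$ leaves a non-empty, $U$-invariant set $\mathcal B$.

Let $B\in\mathcal B$. For each $i$ we have $B\in\mathcal A(U_i)$ and $B\not\le K_i$, so $K_i$ normalizes $B$ by Proposition 2.4. Hence $\mathcal B$ is $G$-invariant. Then $\overline{\langle\mathcal B\rangle}\le U$ is a non-trivial compact normal subgroup of $G$, a contradiction. $\square$

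**Theorem 4.6.** Let $G\in\mathscr S$ not be locally prosoluble.

1. The group $G$ is not uniscalar, and some element of $G$ has unbounded contraction group.
2. No non-trivial locally normal subgroup of $G$ is virtually contained in all others. In particular, $G$ has no hereditarily just infinite open subgroup.
3. If every proper open subgroup of $G$ is compact, then $G$ is a closed, locally primitive automorphism group of a locally finite tree, and some half-tree has non-trivial pointwise stabilizer.

*Proof.* Let $A\in\mathcal O$. By Proposition 4.5 with $K=A$, some conjugate of $A$ other than $A$ is subnormal in $A$. So every member of $\mathcal O$ is compressed by some element of $G$. Part 1 now follows from Lemma 3.4 and Section 1.1.

For part 2, suppose that $K\neq\{1\}$ is locally normal and that $K\cap L$ is open in $K$ for all non-trivial locally normal subgroups $L$. Then $K$ is commensurate with its conjugates, so
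$$\delta(h):=\frac{[K:K\cap hKh^{-1}]}{[hKh^{-1}:K\cap hKh^{-1}]}$$
defines a homomorphism $G\to\mathbb Q_{>0}$. It does not change when $K$ is replaced by an open subgroup of $K$. Its kernel contains the open subgroup $N_G(K)$, hence equals $G$.

By Proposition 4.5, the group $K$ contains some $A\in\mathcal O$, and $A$ is open in $K$ by assumption. If $g$ compresses $A$, then $\delta(g)=[A:gAg^{-1}]>1$, a contradiction.

Now suppose that $K$ is a hereditarily just infinite open subgroup. Every non-trivial locally normal subgroup $L$ is infinite by Proposition 4.5. So $L\cap N_K(L)$ is a non-trivial closed normal subgroup of the open subgroup $N_K(L)$ of $K$, and hence is open in $K$. This has just been excluded.

For part 3, let $\Gamma$ be any graph such that $G\le\mathrm{Aut}(\Gamma)$ is closed with finitely many vertex orbits. Choose a vertex $x$, a wall $A\in\mathcal O\cap\mathcal A(x)$ and an element $g$ that compresses $A$. By Lemma 3.4, the vertices $g^nx$ are pairwise distinct. The half-space $\Gamma_A$ contains $g^{-n}x$ for all $n\ge0$ and misses $g^nx$ for all large $n$. The subgroup $N_G(A)$ is open and proper, hence compact. So $\partial\Gamma_A$ is finite by Lemma 3.5(3).

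Take $\Gamma$ to be a Cayley–Abels graph. Then $\Gamma$ has more than one end, so $G$ splits over a compact open subgroup $U_0$. Since $G$ does not map onto $\mathbb Z$ continuously, we have $G=U_1*_{U_0}U_2$. The factors are proper and open, hence compact. The Bass–Serre tree $T$ is therefore locally finite, and $G$ is a closed subgroup of $\mathrm{Aut}(T)$.

If $U_0\lneq L\lneq U_1$, then $L*_{U_0}U_2$ is a proper, open, non-compact subgroup of $G$, which is impossible. The same holds for $U_2$, so $G$ is locally primitive.

Finally, take $\Gamma=T$. An infinite set of vertices of $T$ with finite boundary contains a half-tree. So $A$ fixes a half-tree pointwise by Lemma 3.5(2). $\square$

The hypothesis of part 3 holds when $G$ has the Howe–Moore property. Indeed, a proper open subgroup $L$ has infinite index, so $\ell^2(G/L)$ has no non-zero invariant vector. The matrix coefficient $1_L$ therefore vanishes at infinity.

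### 4.3. Locally Semiprimitive Groups

The next proof adapts the treatment of components in the Thompson–Wielandt theorem [Tho70], [Wie71]. Note that a vertex-transitive, locally transitive group is transitive on arcs.

**Theorem 4.7.** Let $H\le\mathrm{Aut}(\Gamma)$ be closed, vertex-transitive and locally semiprimitive, and let $x,y$ be adjacent. Then $H^{[1]}_{xy}$ is prosoluble, or there is $g\in H$ for which $\ell_{H_x}(g^n)$ grows linearly in $n$.

*Proof.* By Lemma 3.4, we may assume that no element of $H$ compresses a wall. Suppose that $H_{xy}^{[1]}$ is not prosoluble, that is, $\mathcal A(x)\cap\mathcal A(y)\neq\emptyset$.

An infinite, strictly descending chain in $\mathcal A(x)$ would contain two conjugate members by Lemma 3.5(3), and so would give a compression. Hence there is $B\in\mathcal W$ with $\mathcal A(B)=\{B\}$. By Lemma 3.5(2) and arc-transitivity, we may assume that $B\in\mathcal A(y)\setminus\mathcal A(x)$. Then $B$ fixes $x$ and $y$, and by Lemma 3.5(1) it acts non-trivially on the neighbours of $x$.

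Let $A\in\mathcal A(x)$. By (1), both $A$ and $B$ belong to $\mathcal A(H_{xy})$. Since $A\neq B$ and $\mathcal A(B)=\{B\}$, we have $A\not\le B$. So $B$ normalizes $A$ by Proposition 2.4. Thus $B$ lies in the kernel $L$ of the action of $H_x$ on $\mathcal A(x)$.

The image of $L$ in the local action at $x$ is normal and not semiregular, hence transitive. Consequently, every $A\in\mathcal A(x)\cap\mathcal A(y)$ lies in $\mathcal A(y')$ for all neighbours $y'$ of $x$. By arc-transitivity, a half-space containing both ends of an edge therefore contains both ends of every adjacent edge. It then contains all of $V\Gamma$, contrary to Lemma 3.5(2). $\square$

**Corollary 4.8.** Let $H$ be as in Theorem 4.7, with $\Gamma$ of degree $d$. Suppose that point stabilizers in the local action have no non-trivial abelian normal subgroup. If $H$ has Property FW or is uniscalar, then $|H_x|\le d!\,(d-1)!$.

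*Proof.* Under either hypothesis, $\ell_{H_x}$ is bounded on each cyclic subgroup. So $H_{xy}^{[1]}$ is prosoluble.

Let $z$ be a neighbour of $y$. Since $H_{xy}^{[1]}\unlhd H_y^{[1]}\unlhd H_{yz}$, the group induced by $H_{xy}^{[1]}$ on the neighbours of $z$ is a soluble subnormal subgroup of a point stabilizer. It is therefore trivial, so $H_{xy}^{[1]}\le H_{yz}^{[1]}$. By symmetry and connectedness, $H_{xy}^{[1]}$ does not depend on the edge, and hence is trivial. The bound follows. $\square$

We turn to Tornier's question. Label the edges of the $d$-regular tree $T_d$ by a set $\Omega$ of size $d$ so that each label occurs once at each vertex. For $F\le\mathrm{Sym}(\Omega)$, the group $\mathrm U(F)$ consists of the automorphisms that induce an element of $F$ on the labels at every vertex. If $F$ is transitive, every vertex-transitive group with local action $F$ is conjugate to a subgroup of $\mathrm U(F)$ [BM00, Proposition 3.2.2].

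**Theorem 4.9.** Let $F\le\mathrm{Sym}(\Omega)$ be primitive with $F_\omega$ non-abelian simple. Let $H\le\mathrm{Aut}(T_d)$ be closed and vertex-transitive with local action $F$. Then one of the following holds.

1. $H_x^{[1]}=\{1\}$ and $H_x\cong F$.
2. $H_{xy}^{[1]}=\{1\}$ and $H_x\cong F\times F_\omega$.
3. $H$ is conjugate to $\mathrm U(F)$.

These are the three cases denoted by $\Gamma$, $\Delta$ and $\Phi$ in [Tor23, Section 3.4.3], where the question is whether any others occur.

*Proof.* By (1), the group $H_x^{[1]}/H_{xy}^{[1]}$ is a normal subgroup of $F_\omega$. If it is trivial, then $H_x^{[1]}$ does not depend on $x$, and we are in case 1.

Otherwise it equals $F_\omega$. For each arc $(x,y)$ there is then a unique $A_{xy}\in\mathcal A(x)\setminus\mathcal A(y)$. It is normal in $H_x^{[1]}$ and induces the full stabilizer of $x$ on the neighbours of $y$. By primitivity, the map $y\mapsto A_{xy}$ on the neighbours of $x$ is constant or injective.

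Suppose that it is constant. The maximal normal subgroup $H_{xy}^{[1]}$ of $H_x^{[1]}$ meets $A_{xy}$ in $A_{xy}^\flat$, so it is the centralizer of $A_{xy}/A_{xy}^\flat$. It thus does not depend on $y$. By symmetry it does not depend on the edge, so it is trivial and $H_x^{[1]}\cong F_\omega$.

Let $C$ be the centralizer of $H_x^{[1]}$ in $H_x$. Then $H_x/H_x^{[1]}C$ is a quotient of $F$ that embeds into $\mathrm{Out}(F_\omega)$. The latter is soluble by Schreier's conjecture, a consequence of the classification of finite simple groups. However, $F$ is insoluble, and its proper quotients are quotients of $F_\omega$ because its non-trivial normal subgroups are transitive. Hence $H_x=C\times H_x^{[1]}$, and we are in case 2.

Now suppose that $y\mapsto A_{xy}$ is injective. We claim that $A_{x_1x_0}\in\mathcal A(x_n)$ for every non-backtracking path $x_0,\dots,x_n$ with $n\ge1$. This is clear for $n=1$, and holds by injectivity for $n=2$.

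Let $n\ge3$ and suppose that the claim holds for shorter paths but fails for this one. Then $A:=A_{x_1x_0}$ equals $A_{x_{n-1}x_n}$. Put $B:=A_{x_{n-2}x_{n-1}}$. The claim for the path $x_{n-1},\dots,x_1$ gives $B\in\mathcal A(x_1)$. So $B$ fixes $x_0$ and $x_1$, and therefore normalizes $A$.

On the other hand, $B$ fixes $x_{n-1}$ and induces a point stabilizer of $F$ on its neighbours. A point stabilizer in a non-regular primitive group fixes only one point, so some $b\in B$ moves $x_n$. Then
$$A_{x_{n-1}x_n}=bAb^{-1}=A_{x_{n-1},\,bx_n},$$
contrary to injectivity. This proves the claim.

Thus $A_{xy}$ fixes pointwise the half-tree containing $x$ but not $y$, and induces $F_\omega$ at $y$. Hence, for each $n\ge1$, the fixator of $B(x,n)$ in $H$ induces the full product $\prod F_\omega$, with one factor for each vertex at distance $n$ from $x$. We may assume that $H\le\mathrm U(F)$. By induction, $H_x$ and $\mathrm U(F)_x$ then agree on all balls around $x$. As $H$ is closed and vertex-transitive, $H=\mathrm U(F)$. $\square$

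### 4.4. Expanders

The *Cheeger constant* of a finite graph $\Gamma$ is the minimum of $|\partial S|/|S|$ over all $S\subseteq V\Gamma$ with $0<|S|\le|V\Gamma|/2$.

**Theorem 4.10.** Let $\Gamma$ be a finite graph of degree $d$ and Cheeger constant $h$, and let $H\le\mathrm{Aut}(\Gamma)$ be vertex-transitive. Put $c:=\log_2(d!)$ and $m:=cd/h$. Then $H$ has a normal subgroup $N$ whose orbits have diameter at most $2m^2$ in $\Gamma$ and which satisfies $\nu(H_xN/N)\le m+c$.

*Proof.* A subgroup of $\mathrm{Sym}(d)$ has at most $c$ composition factors. So Lemma 3.5(1) gives
$$\sum\nolimits_{A\in\mathcal W}|\partial\Gamma_A|\le cd\,|V\Gamma|.$$
Consider the $H$-invariant set $\mathcal B:=\{A\in\mathcal W\mid|\Gamma_A|>|V\Gamma|/2\}$. We have
$$\sum_{x\in V\Gamma}|\mathcal A(x)\triangle\mathcal B|=\sum_{A\in\mathcal W}\min\{|\Gamma_A|,|V\Gamma\setminus\Gamma_A|\}\le\frac{cd}{h}\,|V\Gamma|.$$
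By vertex-transitivity, $|\mathcal A(x)\triangle\mathcal B|\le m$ for every $x$.

Put $N:=\langle\mathcal B\rangle$. By Proposition 2.3,
$$\nu\big(H_x^{[1]}/(N\cap H_x^{[1]})\big)\le|\mathcal A(x)\setminus\mathcal B|\le m.$$
Since $\nu(H_x/H_x^{[1]})\le c$, we obtain $\nu(H_xN/N)\le m+c$.

It remains to bound the orbits of $N$. Let $A\in\mathcal B$, and let $k$ be the distance from $x$ to $\Gamma_A$. Along a geodesic from $x$ to $\Gamma_A$, the distance to $\Gamma_A$ takes each of the values $1,\dots,k$. By vertex-transitivity, each of these values is also the distance from $x$ to the half-space of some conjugate of $A$. This yields $k$ distinct members of $\mathcal B\setminus\mathcal A(x)$, so $k\le m$.

As $A$ fixes $\Gamma_A$ pointwise, its elements move $x$ by at most $2m$. Lemma 1.2, with $U=H_x$, now shows that elements of $N$ move $x$ by at most $2m^2$. $\square$

The subgroup $N$ is needed, as the lexicographic product of an expander with the complete graph on five vertices shows.
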